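\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\mathfrak d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Oi}{O(\eps^\infty)}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pt}[1]{\medskip\noindent$\bullet$ {\bf #1}}
\newcommand{\rem}[1]{\medskip\noindent{\it Remark #1:}}
\DeclareMathOperator{\Div}{div}

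\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\centerline{\LARGE\bf Exact solutions for the cascade of phases}

\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small{\bf Abstract.} We study oscillations of wavelength $\eps$ and amplitude $\eps^a$ for the incompressible Euler equations, without viscosity or forcing. For every $a>0$ and all smooth data, Cheverry's approximate solutions are shown to lie within $\Oi$ of exact solutions. When the initial data must be kept unchanged, the expansion is valid in the Gevrey classes of index $s\le 1/(1-a)$, and on the torus this index is optimal. For analytic waves of amplitude one we obtain a uniform life span and a complete expansion. The cascade of phases is then the Taylor series of a single phase.}

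\bigskip

\noindent{\small{\bf R\'esum\'e.} Pour les \'equations d'Euler incompressibles, toute solution BKW r\'eguli\`ere de longueur d'onde $\eps$ et d'amplitude $\eps^a$, $a>0$, est approch\'ee \`a $\Oi$ pr\`es par une solution exacte. \`A donn\'ees fix\'ees, il y a stabilit\'e jusqu'\`a l'indice de Gevrey $1/(1-a)$, qui est optimal sur le tore. Pour les ondes analytiques de grande amplitude, la cascade de phases converge.}

\section{Introduction.}

We are concerned with the Euler equations
\begin{equation}\tag{$\cE$}
\partial_tu+(u\cdot\nabla)u+\nabla p=0,\qquad \Div u=0,\qquad (t,x)\in[0,T]\times\Omega,
\end{equation}
where $\Omega$ is $\RR^d$ or $\TT^d$ and $d\ge2$. We look for solutions which oscillate around a smooth solution $u_0$, with wavelength $\eps$ and amplitude $\eps^a$. Their vorticity has size $\eps^{a-1}$. When $a<1$, the classical energy estimates control them only for times of order $\eps^{1-a}$.

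Cheverry \cite{C} found how to describe such waves for times of order one. For $a=1/l$, his main theorem provides approximate solutions
\begin{equation}\label{chev}
u_0(t,x)+\sum_{k=1}^N\eps^{k/l}\,U_k\bigl(t,x,\varphi^\eps_g(t,x)/\eps\bigr),\qquad
\varphi^\eps_g=\varphi_0+\sum_{k=1}^{l-1}\eps^{k/l}\varphi_k .
\end{equation}
The flow itself creates the shifts $\varphi_k$, and their number grows with $l$. This is the \emph{cascade of phases}. The fields (\ref{chev}) solve $(\cE)$ up to a force whose size is a large power of $\eps$, whereas errors can grow like $\exp(ct\,\eps^{a-1})$. In \cite{C}, exact solutions are obtained only for $l=2$, after a sufficiently large anisotropic viscosity has been added. Waves of amplitude one are not reached on a fixed time interval.

We prove the following results for $(\cE)$ itself.

\medskip\noindent
a) \emph{The force can be removed.} For every $l$ and all smooth data, (\ref{chev}) is the asymptotic expansion of a family of exact solutions. This holds on any compact time interval on which $u_0$ is smooth (Theorem \ref{main}). The initial data are modified by $\Oi$.

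\medskip\noindent
b) \emph{Amplitude one can be reached.} For analytic data, the life span is bounded below independently of $\eps$, and the solution has a complete expansion with one phase (Theorem \ref{large}). The cascade is the convergent Taylor series in time of that phase (Corollary \ref{casc}).

\medskip\noindent
c) \emph{The threshold for stability is $s=1/(1-a)$.} Data of Gevrey index $s\le1/(1-a)$ need not be modified (Theorem \ref{stab}). For any larger index this is false on the torus (Theorem \ref{inst}).

\medskip
All the positive results come from one estimate. Put $\delta=\eps^a$. In the Lagrangian coordinates of the \emph{exact mean flow}, every term which loses a derivative carries a factor $\delta$. The radius of analyticity therefore decreases by only $O(\delta)$ on $[0,T]$. Now a smooth function can be cut off at the frequency $\delta^{-1/2}$ with an error $\Oi$, and it is then analytic and bounded in a strip of width $\delta^{1/2}\gg\delta$. The main technical point is to bound the Leray projector in analytic norms, uniformly in $\eps$ and without loss of radius, when the phase is curved.

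Section 2 states the main theorem and reduces it to analytic data. Section 3 deals with large amplitudes and with earlier work. Section 4 contains the analytic construction, and Section 5 the discussion of stability.

{\small\tableofcontents}

\section{Exact oscillations in the variables $(t,x)$.}

\subsection{Notations.}

\pt{Profiles and phases.} Let $\TT=\RR/\ZZ$. A \emph{profile} is a function $W$ of $(x,\theta)\in\Omega\times\TT$, and $H^m$ denotes the Sobolev space in these variables. Functions of $x$ alone are regarded as profiles. We write $\bar W$ for the mean in $\theta$, $W^*=W-\bar W$, and $\partial_\theta^{-1}$ for the primitive with mean zero. The operators $\nabla$ and $\Div$ do not act on $\theta$, and $(\nabla u)_{ij}=\partial_ju_i$. The symbol $\partial$ stands for any first derivative in $(x,\theta)$.

A \emph{phase} is a real function $\varphi$ on $\RR^d$ with $\nabla\varphi\in C_b^\infty(\Omega)$ and $\inf|\nabla\varphi|>0$. On the torus we also require $e^{2\pi i\varphi/\eps}$ to be periodic, and $\eps$ takes only values for which this holds.

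\pt{Families.} A family of profiles, indexed by $\eps$, is \emph{bounded} if each of its derivatives in $(t,x,\theta)$ is bounded in $C([0,T];L^2)$. A family of phases is bounded if each derivative of positive order is bounded in $L^\infty$ and $|\nabla\varphi|\ge c>0$. A family is $\Oi$ if all its derivatives, including that of order zero, are $O(\eps^N)$ for every $N$. Here the norm is that of $C([0,T];L^2)$ for profiles, and that of $L^\infty$ for differences of phases and for the eikonal equation. The index $\eps$ is often omitted.

We also use the Gevrey norms $\sup_\alpha C^{-|\alpha|}\,|\alpha|!^{-s}\,\|\partial^\alpha f\|$, where $s\ge1$ and $C$ is fixed independently of $\eps$. They define $G^s$ when $\|\cdot\|$ is the $L^2$ norm, and $G_b^s$ when it is the $L^\infty$ norm.

\pt{Derivatives and projectors.} Set
\[
[W]_\varphi(x)=W\bigl(x,\varphi(x)/\eps\bigr),\qquad
D_\varphi=\nabla+\eps^{-1}\nabla\varphi\,\partial_\theta,\qquad
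D^0_\varphi=\partial_t+\eps^{-1}\partial_t\varphi\,\partial_\theta .
\]
For bounded phases, $\|[W]_\varphi\|_{H^m}\le C_m\eps^{-m}\|W\|_{H^{m+1}}$. Let $\PP$ be the Leray projector, and let $\PP_\varphi$ be the orthogonal projector of $L^2(\Omega\times\TT)$ onto $\{W\,;\,D_\varphi\cdot W=0\}$. On the mode $e^{2\pi ik\theta}$ it acts as $e^{-2\pi ik\varphi/\eps}\,\PP\,e^{2\pi ik\varphi/\eps}$. Hence
\begin{equation}\label{restr}
[\PP_\varphi W]_\varphi=\PP[W]_\varphi .
\end{equation}
Lemma \ref{comm} will show that $\PP_\varphi$ is bounded on each $H^m$, uniformly in $\eps$.

The phase can be changed from $\varphi$ to $\tilde\varphi$ through the substitution
\begin{equation}\label{gauge}
W(x,\theta)\longmapsto W\bigl(x,\theta+(\varphi-\tilde\varphi)/\eps\bigr).
\end{equation}
It preserves $\bar W$ and the oscillating function. It conjugates $D_\varphi$, $D_\varphi^0$, $\PP_\varphi$ to $D_{\tilde\varphi}$, $D_{\tilde\varphi}^0$, $\PP_{\tilde\varphi}$. If $\varphi-\tilde\varphi=\Oi$, it modifies a bounded family by $\Oi$.

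\pt{WKB families.} Fix a solution $u_0\in C^\infty([0,T];H^\infty)$ of $(\cE)$, with pressure $p_0$. Fix $a\in(0,1]$ and put $\delta=\eps^a$. The \emph{data} are bounded families of profiles $B(x,\theta)\in\RR^d$ and of phases $\psi(x)$.

A \emph{WKB family with data} $(B,\psi)$ is a pair $(U,\varphi)$ on $[0,T]$, with $U=u_0+\delta W$ and with $W$, $\varphi$ bounded, such that
\begin{equation}\label{wkb}
\begin{array}{ll}
\Div\bar U=0,&\partial_t\varphi+\bar U\cdot\nabla\varphi=\Oi,\\[2pt]
D_\varphi\cdot U=\Oi,\qquad&\PP_\varphi\bigl(D^0_\varphi U+(U\cdot D_\varphi)U\bigr)=\Oi,
\end{array}
\end{equation}
and such that $\varphi(0)-\psi$ and $W(0)-\PP_\psi B$ are $\Oi$. By Lemma \ref{star}, any such bounded solution of (\ref{wkb}) has the data $(W(0),\varphi(0))$. The family is \emph{exact} if the right-hand sides in (\ref{wkb}) vanish. In that case, by (\ref{restr}), $[U]_\varphi$ is a smooth solution of $(\cE)$.

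\subsection{Exact solutions with a prescribed expansion.}

\pt{The main result.}

\begin{theo}\label{main}
Let $a\in(0,1]$, let $u_0$ be a smooth solution on $[0,T]$ as above, and let $(B,\psi)$ be any data. For $\eps$ small enough there is an exact WKB family $(\tilde U,\tilde\varphi)$ on $[0,T]$ with these data. Every WKB family $(U,\varphi)$ with the same data satisfies
\[
U-\tilde U=\Oi,\qquad \varphi-\tilde\varphi=\Oi,\qquad [U]_\varphi-[\tilde U]_{\tilde\varphi}=\Oi .
\]
\end{theo}

To apply this to (\ref{chev}), we recall \cite[Proposition 4.1 and Remark 2.2.2]{C}. Let $\Omega=\RR^d$ and $l\ge1$, and let $\varphi_0$ be a phase transported by $u_0$. Prescribe initial values in $H^\infty$ for the phase shifts, for the divergence free means of the profiles, and for the components of their oscillating parts orthogonal to $\nabla\varphi_0$. Then there are formal series
\[
U=u_0+\sum_{k\ge1}\eps^{k/l}\,\hat U_k,\qquad \varphi=\varphi_0+\sum_{k\ge1}\eps^{k/l}\varphi_k,
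\]
with coefficients in $C^\infty([0,T];H^\infty)$ for $k\ge1$, which solve the equations (\ref{wkb}) to all orders. Their Borel sums form a WKB family. The profiles $U_k$ of (\ref{chev}) are obtained from the $\hat U_k$ by a Taylor expansion in the bounded shift $(\varphi-\varphi_g^\eps)/\eps$. Theorem \ref{main} therefore gives:

\begin{cor}\label{noforce}
For every $l\ge1$ and all such initial values, there are smooth solutions $u^\eps$ of $(\cE)$ on $[0,T]$ such that, for all $N$ and $m$,
\[
\sup_{t\in[0,T]}\Bigl\|u^\eps-u_0-\sum_{k=1}^N\eps^{k/l}\,[U_k]_{\varphi_g^\eps}\Bigr\|_{H^m}\le C_{N,m}\,\eps^{\frac{N+1}l-m}.
\]
\end{cor}

\pt{Some comments.}

\rem{2.2.1} Corollary \ref{noforce} says that the corrector in \cite[Theorem 2.1]{C} can be chosen so that the source term vanishes. The proof of Theorem \ref{main} does not use the construction of \cite{C}.

\rem{2.2.2} No smallness of $T$ or of $B$ is required. The phase is only assumed to be nonstationary. In particular, we do not need the fixed transverse direction used in \cite[Sections 4.3 and 5.2]{C}.

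\rem{2.2.3} The initial value of the exact solution is prescribed up to $\Oi$. When $a<1$ this freedom cannot be dispensed with in general, as Theorem \ref{inst} shows.

\subsection{Reduction to analytic data.}

Let $S_\lambda$ be a smooth, even Fourier cutoff in $(x,\theta)$, with symbol equal to $1$ for $|\zeta|\le\lambda$ and to $0$ for $|\zeta|\ge2\lambda$. A function with spectrum in $|\zeta|\le2\lambda$ is entire. Its $L^2$ or $L^\infty$ norm on a plane $\mathrm{Im}\,(x,\theta)=\eta$ is at most $e^{C\lambda|\eta|}$ times its norm on the real domain. A bound \emph{on the strip of width $\rho$} will mean a bound on all these planes with $|\eta|<\rho$.

Put $\Lambda_0=\delta^{-1/2}$ and
\begin{equation}\label{vg}
v=S_{\Lambda_0}u_0,\qquad g=\delta^{-1}\bigl(S_{\Lambda_0}((u_0\cdot\nabla)u_0)-(v\cdot\nabla)v\bigr),\qquad p_v=S_{\Lambda_0}p_0 .
\end{equation}
Then $v-u_0$ and $g$ are $\Oi$, and
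\begin{equation}\label{veq}
\partial_tv+(v\cdot\nabla)v+\nabla p_v=-\delta g,\qquad\Div v=0 .
\end{equation}
Both $v$ and $g$ are bounded in each $H^m$ on the strip of width $\delta^{1/2}$. The next statement is proved in Section 4.4.

\begin{prop}\label{inter}
Let $(\tilde B,\tilde\psi)=(B,\psi)+\Oi$ and $K\delta\le\rho\le\delta^{1/2}$. Assume that $\tilde B$ and $\nabla\tilde\psi$ are holomorphic on the strip of width $\rho$, and that for each $m$ they are bounded there in $H^m$ and in $W^{m,\infty}$ respectively, uniformly in $\eps$. Assume that $K$ exceeds a constant which depends only on these bounds, on $u_0$, on $T$ and on $\inf|\nabla\psi|$. Then for small $\eps$ the system (\ref{wkb}), with zero right-hand sides, has a smooth solution $(\tilde U,\tilde\varphi)$ on $[0,T]$ such that
\[
\tilde U(0)=v(0)+\delta\,\PP_{\tilde\psi}\tilde B,\qquad\tilde\varphi(0)=\tilde\psi .
\]
\noindent i) If $\delta/\rho\to0$, this solution is a WKB family with data $(B,\psi)$.

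\noindent ii) Every WKB family with data $(B,\psi)$ differs from $(\tilde U,\tilde\varphi)$ by $\Oi$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Apply the proposition with $\rho=\delta^{1/2}$, $\tilde B=S_{\Lambda_0}B$ and $\tilde\psi=S_{\Lambda_0}\psi$. The estimate on $[U]_\varphi$ follows from those on $U$ and $\varphi$, since restriction costs only powers of $\eps$.
\end{proof}

\section{The sum of the cascade.}

\subsection{Waves of amplitude one.}

When $a=0$, the oscillations act on the mean flow at leading order. The expected limit is the system
\begin{equation}\label{modul}
\left\{\begin{array}{l}
\partial_t\varphi+\bar U\cdot\nabla\varphi=0,\qquad\Div\bar U=0,\qquad U^*\cdot\nabla\varphi=0,\\[2pt]
\partial_tU+(U\cdot\nabla)U-(\partial_\theta^{-1}\Div U^*)\,\partial_\theta U+\nabla\bar p+\partial_\theta P\,\nabla\varphi=0 .
\end{array}\right.
\end{equation}
Modulation equations of this type were proposed by Serre \cite{Se}. They are not hyperbolic, and for this reason they are set aside in \cite[Section 3.5]{C}. For analytic data they do describe the exact solutions.

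\begin{theo}\label{large}
Let $\psi$ be a phase independent of $\eps$, with $\nabla\psi\in G_b^1$. Let $B^\eps$ be bounded in $G^1$, with an asymptotic expansion $\sum_k\eps^kB_k$ in that space. There is $T>0$ such that, for all $\eps\in(0,1]$, the solution of $(\cE)$ with initial value $\PP[B^\eps]_\psi$ exists on $[0,T]$ and equals $[U^\eps]_{\varphi^\eps}$, where $U^\eps$ and $\varphi^\eps$ are bounded. In every space $C([0,T];H^m)$,
\[
U^\eps\sim\sum_{k\ge0}\eps^kU^{(k)},\qquad\varphi^\eps-\psi\sim\varphi^{(0)}-\psi+\sum_{k\ge1}\eps^k\varphi^{(k)} .
\]
The pair $(U^{(0)},\varphi^{(0)})$ solves (\ref{modul}). The Taylor series of $\varphi^{(0)}$ at $t=0$ converges to $\varphi^{(0)}$ on $[0,T]$, uniformly in $x$.
\end{theo}

The proof is in Section 4.5. In particular, the solution is
\[
U^{(0)}\bigl(t,x,\eps^{-1}\varphi^{(0)}+\varphi^{(1)}\bigr)+O(\eps)\qquad\text{in }L^2\cap L^\infty .
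\]

\subsection{The phase shifts as Taylor coefficients.}

It is argued in \cite[Section 3.5]{C} that a wave of amplitude one needs infinitely many phase shifts. We can now identify and sum them.

\begin{cor}\label{casc}
Take $u_0=0$, $a=1/l$, and the data of Theorem \ref{large}. If a WKB family with these data has the phase $\psi+\sum_{k=1}^{l-1}\eps^{k/l}\varphi_k+O(\eps)$, then
\[
\varphi_k(t,x)=\frac{t^k}{k!}\,\partial_t^k\varphi^{(0)}(0,x),\qquad1\le k<l .
\]
Thus $\varphi_k$ does not depend on $l>k$, and $\psi+\sum_{k\ge1}\varphi_k$ converges to $\varphi^{(0)}$ for small $t$.
\end{cor}

\begin{proof}
The pair $\bigl(\delta U^\eps(\delta t),\varphi^\eps(\delta t)\bigr)$ is an exact WKB family with the same data. Its phase is $\varphi^{(0)}(\delta t,x)+O(\eps)$, and $\delta^l=\eps$. Apply the second assertion of Theorem \ref{main}.
\end{proof}

\subsection{Earlier work.}

\pt{Oscillating solutions.} The case $a=1$ is weakly nonlinear geometric optics, where $\nabla u$ is bounded and the energy method applies. Exact solutions of large amplitude are known for special structures, such as those of DiPerna and Majda \cite{DM} and of Cheverry and Gu\`es \cite{CG}. For hyperbolic systems, the case $a=1/2$ and its instabilities are studied in \cite{CGM}.

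The closest recent result that we know is a step in the blow-up construction of OpenAI, as presented by Zheng \cite{Z}. There a wave of frequency $k$, with Gevrey-2 coefficients and a phase linear in the Lagrangian labels, is corrected to an exact solution. Its amplitude is $k^{-1}$ times factors bounded by a small power of $k$, so that $a$ is close to $1$. The lifted and pulled-back equation, and the elimination of the pressure by coercivity, appear there in the frame of the \emph{background} flow. Both are used below in the frame of the exact mean flow. Alp\"oge, Buckmaster and Coiculescu \cite{ABC} use frequency truncation and the freedom to choose the initial values of correctors, under an upper bound on the Hessian of the pressure. We assume no such bound.

\pt{Analytic methods.} Analyticity overcomes the Kelvin--Helmholtz instability of a single thin vortex layer in the plane \cite{BP,CLS,EFM}. Theorem \ref{large} is an analogue for layers which fill the domain. The use of analytic solutions in an unstable singular limit, followed by exponentially small perturbations, is known from plasma models \cite{Gr1,HI}. Following the mean flow is a classical idea in the study of waves \cite{AM}. Our norms are those of Nelson's analytic vectors \cite{Ne}, handled as generator functions \cite{GN}. The fixed point argument is a version of the abstract Cauchy--Kovalevskaya theorem \cite{Ni}.

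\section{Euler equations in the frame of the mean flow.}

In Sections 4.1 to 4.3 the parameters $\eps\in[0,1]$, $\rho\in(0,1]$ and $\delta$ are independent. We write $(B,\psi)$ for the analytic data and put $\nu=\nabla\psi$. Fix an integer $r>(d+3)/2$. The standing hypothesis is:

\medskip\noindent
(H) \emph{The real functions $v(t,\cdot)$, $g(t,\cdot)$, $\nu$, $B$ are smooth and extend holomorphically to the strip of width $\rho$. On that strip, $v$ and $\nu$ are bounded by $M$ in $W^{r+3,\infty}$, while $g$ and $B$ are bounded by $M$ in $H^r$. Moreover $\Div v=0$, and $|\nu|\ge1/M$ on $\Omega$.}

\medskip\noindent
The constants $c$ and $C$ depend on $d,r,M,T$, but not on $\eps,\rho,\delta$.

\subsection{Preliminaries.}

\pt{Fields which preserve the phase.} Put $n=\nu/(\nu\cdot\nu)$ and
\[
Z_0=n\cdot\nabla,\qquad Z_j=\partial_j-\nu_jZ_0\quad(1\le j\le d),\qquad Z_{d+1}=\partial_\theta .
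\]
Each $Z_j\psi$ is constant. These fields generate all derivatives, since $\partial_j=Z_j+\nu_jZ_0$.

Let $\md=\eps\nabla+\nu\,\partial_\theta$ and
\[
\cH=\{b\in L^2\,;\ \Div\bar b=0,\ \md\cdot b^*=0\}.
\]
The orthogonal projector $\PP^\eps$ onto $\cH$ is $\PP_\psi$ when $\eps>0$. For $\eps=0$ it is $\PP^0b=\PP\bar b+b^*-n(\nu\cdot b^*)$. Given a real symmetric matrix $G(x)\ge c$ in $C_b^\infty$, let $T_Gf$ be the unique $b\in\cH$ such that $Gb-f\in\cH^\perp$. Thus $T_I=\PP^\eps$. The following lemma uses only the bounds on the real domain.

\begin{lem}\label{comm}
For each $m$, $T_G$ is bounded on $H^m$, uniformly in $\eps\in[0,1]$. The bound depends only on the lower bounds for $G$ and $|\nu|$ and on their $W^{m,\infty}$ norms. Moreover
\begin{equation}\label{ZT}
Z_jT_Gf=T_G\bigl(Z_jf+A_jf+A_j'\,T_Gf\bigr)+A_j''\,T_Gf .
\end{equation}
The three matrices vanish for $j=d+1$. For $Z_j=z\cdot\nabla$ they are
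\[
A_j=(\nabla z)^T,\qquad A_j'=(\Div z)G-Z_jG-(\nabla z)^TG-G\,\nabla z,\qquad A_j''=\nabla z-(\Div z)I .
\]
\end{lem}

\begin{proof}
The $L^2$ bound is the Lax--Milgram lemma, and $\partial_\theta$ commutes with $T_G$. Let $Y_h$ be the flow of $z$, and $J=\nabla Y_h$. Since $z\cdot\nabla\psi$ is constant, $J^T(\nu\circ Y_h)=\nu$. By Piola's identity, the map $b\mapsto b_h=(\det J)J^{-1}\,b\circ Y_h$ is therefore a bijection of $\cH$. The map $f\mapsto f_h=J^Tf\circ Y_h$ satisfies $\int f_h\cdot b_h=\int f\cdot b$, so it is a bijection of $\cH^\perp$. Consequently
\[
(\det J)J^{-1}\,(T_Gf)\circ Y_h=T_{G_h}f_h,\qquad G_h=(\det J)^{-1}J^T(G\circ Y_h)J .
\]
If $f\in H^1$, the right-hand side is differentiable in $L^2$ at $h=0$. This gives (\ref{ZT}), in which $\eps$ does not appear. The $H^m$ bounds follow by induction on $m$.
\end{proof}

\begin{lem}\label{star}
Let $f\in H^\infty$ and $\pi=(1-\PP^\eps)f^*$. For every $N$,
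\begin{equation}\label{exp}
\pi=\sum_{k<N}(\eps\cD)^k\bigl(n\,\partial_\theta^{-1}(\md\cdot f^*)\bigr)+(\eps\cD)^N\pi,
\end{equation}
where $(\cD\pi)_j=\partial_\theta^{-1}\bigl(\sum_in_i(\partial_j\pi_i-\partial_i\pi_j)-n_j\Div\pi\bigr)$. In particular, if $f$ and $\psi$ are bounded families with $\Div\bar f=0$ and $D_\psi\cdot f=\Oi$, then $f-\PP_\psi f=\Oi$.
\end{lem}

\begin{proof}
The operators $\md_i$ commute, so $e_i\,\md_jh-e_j\,\md_ih\in\cH$ for every smooth scalar $h$ of mean zero. Since $\pi\in\cH^\perp$, we get $\md_i\pi_j=\md_j\pi_i$. Multiply by $n_i$ and sum over $i$:
\[
\partial_\theta\pi_j=n_j\,(\nu\cdot\partial_\theta\pi)+\eps\sum_in_i(\partial_j\pi_i-\partial_i\pi_j).
\]
Also $\nu\cdot\partial_\theta\pi=\md\cdot f^*-\eps\Div\pi$. This is (\ref{exp}) for $N=1$. Iterate, and use Lemma \ref{comm} to bound the last term.
\end{proof}

\pt{Analytic norms.} For a word $I=(i_1,\dots,i_m)$ put $Z^I=Z_{i_1}\cdots Z_{i_m}$. Define
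\[
\|f\|_\tau=\sum_{m\ge0}\frac{\tau^m}{m!}\sum_{|I|=m}\|Z^If\|_{H^r},\qquad
\|f\|_\tau'=\frac{d}{d\tau}\|f\|_\tau=\sum_j\|Z_jf\|_\tau .
\]
Let $E_\tau$ be the corresponding Banach space, with $E_0=H^r$. Define $|h|_\tau$ in the same way, with $W^{r,\infty}$ in place of $H^r$. The sign $\ll$ denotes the coefficientwise inequality between series in $\tau$. Leibniz' rule gives
\begin{equation}\label{N1}
\|fh\|_\tau\ll C\|f\|_\tau\|h\|_\tau,\qquad\|hf\|_\tau\ll C|h|_\tau\|f\|_\tau .
\end{equation}
These inequalities may be differentiated in $\tau$.

By (H), $\nu\cdot\nu$ stays away from zero on a strip of width $c\rho$. Cauchy's inequality on $m$ nested strips then gives $\|Z^If\|_{H^r}\le(Cm/\rho)^m\sup_{|\eta|<c\rho}\|f(\cdot+i\eta)\|_{H^r}$ for $|I|=m$. Hence, for $\tau$ smaller than another constant times $\rho$,
\begin{equation}\label{N2}
\|f\|_\tau\le2\sup_{|\eta|<c\rho}\|f(\cdot+i\eta)\|_{H^r},\qquad
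|h|_\tau\le2\sup_{|\eta|<c\rho}\|h(\cdot+i\eta)\|_{W^{r,\infty}} .
\end{equation}
All radii below lie in this range. In particular $|\nu|_\tau\le C$. By convexity in $\tau$, for $\tau<\tau_1$,
\begin{equation}\label{N3}
\|\partial f\|_\tau\le C\|f\|_\tau',\qquad\|f\|'_\tau\le(\tau_1-\tau)^{-1}\|f\|_{\tau_1}.
\end{equation}
Using this $k$ times with the step $\tau/k$, we find
\begin{equation}\label{N4}
\|f\|_{H^{r+k}}\le(Ck/\tau)^k\,\|f\|_\tau .
\end{equation}
Finally,
\begin{equation}\label{N5}
\|\partial f\;\partial h\|_\tau\le C\bigl(\|f\|_\tau\|h\|_\tau'+\|f\|_\tau'\|h\|_\tau\bigr).
\end{equation}
Indeed, $\|fh\|_{H^r}\le C(\|f\|_{H^{r-1}}\|h\|_{H^r}+\|f\|_{H^r}\|h\|_{H^{r-1}})$, and Leibniz' rule carries this over to the analytic norms. The norm of $\partial f$ built on $H^{r-1}$ is at most $C\|f\|_\tau$, because $\|Z_iZ^If\|_{H^{r-1}}\le C\|Z^If\|_{H^r}$. The mean in $\theta$ and $\partial_\theta^{-1}$ commute with the $Z_j$, so they are bounded on $E_\tau$.

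\begin{lem}\label{anaT}
Suppose that $G\ge c$ on $\Omega$, and that $G$ is holomorphic and bounded by $C$ in $W^{r+1,\infty}$ on a strip of width $c\rho$. There are $c',C'>0$ such that $\|T_Gf\|_\tau\le C'\|f\|_\tau$ for all $\tau\le c'\rho$ and $\eps\in[0,1]$.
\end{lem}

\begin{proof}
Let $k_0$ bound $T_G$ on $H^r$. Let $\beta(\tau)=C\sum_j(|A_j|_\tau+|A_j'|_\tau+|A_j''|_\tau)$, with the constant of (\ref{N1}). Let $k(\tau)$ be the series with nonnegative coefficients which solves
\[
k'=\beta\,(2k+k^2),\qquad k(0)=k_0 .
\]
We claim that $\|T_Gf\|_\tau\ll k(\tau)\|f\|_\tau$ for all $f\in H^\infty$. This is true in degree zero. If it holds up to degree $m$, then up to that degree (\ref{ZT}) gives
\[
\|T_Gf\|_\tau'\ll k\,\bigl(\|f\|_\tau'+\beta\|f\|_\tau+\beta k\|f\|_\tau\bigr)+\beta k\|f\|_\tau=\bigl(k\|f\|_\tau\bigr)' .
\]
So it holds up to degree $m+1$. Explicitly, $k=2q/(1-q)$ with $q=\frac{k_0}{k_0+2}\exp(2\int_0^\tau\beta)$. By (\ref{N2}), $\beta\le C$. Hence $k\le2k_0$ for $\tau\le c'\rho$, if $c'$ is small.
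\end{proof}

\subsection{The Lagrangian system.}

Here $\eps>0$, $\delta>0$, and (\ref{veq}) holds. Let $(U,\varphi)$ satisfy
\[
\Div\bar U=0,\qquad\partial_t\varphi+\bar U\cdot\nabla\varphi=0,\qquad\varphi(0)=\psi .
\]
Let $X(t,y)$ be the flow of $\bar U$ and $F=\nabla X$. Then $\det F=1$ and $\varphi\circ X=\psi$. Define $b(t,y,\theta)$ by
\begin{equation}\label{defb}
U\circ X=v(X)+\delta\,Fb .
\end{equation}
The equation of the flow and its gradient are
\begin{equation}\label{XF}
\partial_tX=v(X)+\delta F\bar b,\qquad\partial_tF=(\nabla v)(X)\,F+\delta\,\nabla(F\bar b).
\end{equation}
Piola's identity gives $(D_\varphi\cdot U)\circ X=\delta\,D_\psi\cdot b$. The chain rule gives
\[
\bigl(D^0_\varphi U+(U\cdot D_\varphi)U\bigr)\circ X=\partial_t(U\circ X)+\delta\,(b^*\cdot D_\psi)(U\circ X).
\]
The only singular coefficient here is $\eps^{-1}\nu\cdot b^*=\partial_\theta^{-1}(D_\psi\cdot b^*-\Div b^*)$. Put
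\[
Q(F,b)=(b\cdot\nabla)(F\bar b)+(b^*\cdot\nabla)(Fb)-(\partial_\theta^{-1}\Div b^*)\,F\partial_\theta b .
\]
Using (\ref{veq}) and (\ref{XF}), we obtain the identity
\begin{equation}\label{ident}
\begin{split}
&\delta^{-1}\bigl(D^0_\varphi U+(U\cdot D_\varphi)U+\nabla p_v\bigr)\circ X\\
&\qquad=F\partial_tb+2(\nabla v)(X)Fb-g(X)+\delta\,Q(F,b)+\delta\,(\partial_\theta^{-1}D_\psi\cdot b^*)\,F\partial_\theta b .
\end{split}
\end{equation}
As in Lemma \ref{comm}, the map $f\mapsto F^Tf\circ X$ sends $\ker\PP_\varphi$ onto $\cH^\perp$. So, if $b\in\cH$, the momentum equation is equivalent to
\begin{equation}\label{beq}
\partial_tb=T_GF^T\bigl(g(X)-2(\nabla v)(X)Fb-\delta\,Q(F,b)\bigr),\qquad G=F^TF .
\end{equation}
The parameter $\eps$ now occurs only in $T_G$. Each derivative of an unknown comes with a factor $\delta$.

We treat $X$, $F$, $b$ as independent unknowns. Let $X_0$ be the flow of $v$ and $F_0=\nabla X_0$. Write
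\[
X=X_0+\rho\,\xi,\qquad F=F_0+\Phi,\qquad\cU=(\xi,\Phi,b),\qquad\kappa=\delta/\rho .
\]
Then (\ref{XF}) and (\ref{beq}) become
\begin{equation}\label{S}
\partial_t\cU=\cN(\cU):=\cA(\cU)+\kappa\,\cB(\cU),\qquad\cU(0)=(0,0,\PP^\eps B),
\end{equation}
with
\[
\cA=\begin{pmatrix}\rho^{-1}\bigl(v(X)-v(X_0)\bigr)\\(\nabla v)(X)F-(\nabla v)(X_0)F_0\\T_GF^T\bigl(g(X)-2(\nabla v)(X)Fb\bigr)\end{pmatrix},\qquad
\cB=\begin{pmatrix}F\bar b\\\rho\,\nabla(F\bar b)\\-\rho\,T_GF^TQ(F,b)\end{pmatrix}.
\]

Conversely, take a smooth real solution of (\ref{S}) with $F$ invertible. Then $b\in\cH$, because $T_G$ takes its values in $\cH$. Next, $\partial_t(F-\nabla X)=(\nabla v)(X)(F-\nabla X)$, so $F=\nabla X$. It follows that
\[
\partial_tF=(\nabla v)(X)F+\delta(\bar b\cdot\nabla)F+\delta F\nabla\bar b,\qquad\partial_t\det F=\delta\,\bar b\cdot\nabla\det F .
\]
Hence $\det F=1$. Since $X-y$ is bounded, $X(t,\cdot)$ is a diffeomorphism. Define $U$ by (\ref{defb}), and $\varphi=\psi\circ X^{-1}$. By (\ref{ident}), this pair solves (\ref{wkb}) with zero right-hand sides.

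\subsection{Analytic solutions.}

\begin{prop}\label{CK}
Assume {\rm(H)}. There are $c,\kappa_0,C>0$, depending only on $d,r,M,T$, with the following property. Put $\tau_0=c\rho$ and $\tau(t)=\tau_0(2-t/T)$. For all $\eps\in[0,1]$ and $\kappa\in\CC$ with $|\kappa|\le\kappa_0$, the system (\ref{S}) has a solution on $[0,T]$ such that
\[
\|\cU(t)\|_{\tau(t)}\le C,\qquad\|\xi(t)\|_{\tau(t)}+\|\Phi(t)\|_{\tau(t)}\le C|\kappa| .
\]
This solution is holomorphic in $\kappa$, and real when $\kappa$ is real.
\end{prop}

\begin{proof}
\emph{Step 1: the coefficients.} By Gronwall's lemma, $X_0$ extends holomorphically to a strip of width $c\rho$. On that strip $|X_0(t,y+i\eta)-X_0(t,y)|\le\rho/4$, and $F_0$ is bounded in $W^{r+2,\infty}$. For $h=\nabla v$ or $h=g$, write
\[
h(X_0+\rho\xi)=\sum_\alpha h_\alpha\,\xi^\alpha,\qquad h_\alpha=\frac{\rho^{|\alpha|}}{\alpha!}(\partial^\alpha h)(X_0).
\]
Cauchy's inequality bounds the derivatives of order $\le r$ of $h_\alpha$ at $y+i\eta$ by $C^{|\alpha|+1}h^\sharp(X_0(t,y))$. Here $h^\sharp(x)$ is the supremum of the derivatives of order $\le r$ of $h$ on the complex ball of center $x$ and radius $\rho/2$.

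For $h=\nabla v$, the function $h^\sharp$ is bounded. For $h=g$, it is bounded in $L^2$ by the mean value inequality, and $X_0$ preserves volume. By (\ref{N2}), we get $|h_\alpha|_\tau\le C^{|\alpha|+1}$ in the first case and $\|h_\alpha\|_\tau\le C^{|\alpha|+1}$ in the second. Therefore
\[
g(X),\qquad(\nabla v)(X)-(\nabla v)(X_0),\qquad\rho^{-1}\bigl(v(X)-v(X_0)\bigr)
\]
are bounded, Lipschitz, holomorphic functions of $\xi$, from a small ball of $E_\tau$ into $E_\tau$. The radius of this ball does not depend on $\rho$.

Lemma \ref{anaT} applies to $G_0=F_0^TF_0$ and to $I$. With $\Gamma=F^TF-G_0$,
\begin{equation}\label{neum}
T_G=(1+T_{G_0}\Gamma)^{-1}T_{G_0}.
\end{equation}
This formula also defines $T_G$ for complex $\Phi$. For small $\|\Phi\|_\tau$, it shows that $T_G$ is a bounded, Lipschitz, holomorphic function of $\Phi$ with values in $\cL(E_\tau)$.

Choose $\tau_0=c\rho$ so that all this holds for $0\le\tau\le3\tau_0$. Choose $c_1\le1$ so that it holds, with $F$ invertible, for $\|\xi\|_\tau+\|\Phi\|_\tau\le c_1$.

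\emph{Step 2: the estimates.} For $\kappa=0$ the system has the solution $\cU_\ast=(0,0,b_\ast)$, where $b_\ast$ solves a linear differential equation with bounded coefficients in $E_{3\tau_0}$. Thus $\|b_\ast\|_{3\tau_0}\le R$ for a constant $R$. By (\ref{N3}), $\rho\|\cU_\ast\|'_\tau\le C$ for $\tau\le2\tau_0$. Let
\[
\cO_\tau=\{\|\xi\|_\tau+\|\Phi\|_\tau\le c_1,\ \|b\|_\tau\le R+1\}.
\]
Take $\cU_1,\cU_2\in\cO_\tau$ with $0\le\tau\le2\tau_0$, and put $e=\cU_1-\cU_2$. Step 1 and (\ref{N1}), (\ref{N3}), (\ref{N5}) give a constant $L$ such that
\begin{equation}\label{lip}
\begin{split}
\|\cA(\cU_1)-\cA(\cU_2)\|_\tau&\le L\|e\|_\tau,\qquad\qquad\|\cB(\cU_1)\|_\tau\le L\bigl(1+\rho\|\cU_1\|_\tau'\bigr),\\
\|\cB(\cU_1)-\cB(\cU_2)\|_\tau&\le L\bigl(1+\rho\|\cU_1\|_\tau'+\rho\|\cU_2\|_\tau'\bigr)\|e\|_\tau+L\rho\|e\|_\tau' .
\end{split}
\end{equation}
The last term of $Q$ is the only one with two differentiated factors, and it is handled by (\ref{N5}).

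\emph{Step 3: the fixed point.} Let $\gamma=8L$ and $\mu=\tau_0/T$. On functions continuous in time with values in $H^\infty$, use the complete norm
\[
\tn{e}=\sup_t\,\mathrm e^{-\gamma t}\|e(t)\|_{\tau(t)}+\int_0^T\mathrm e^{-\gamma t}\bigl(\gamma\|e(t)\|_{\tau(t)}+\mu\|e(t)\|'_{\tau(t)}\bigr)dt .
\]
For fixed $f$, the time derivative of $\mathrm e^{-\gamma t}\|f\|_{\tau(t)}$ is $-\mathrm e^{-\gamma t}(\gamma\|f\|_{\tau(t)}+\mu\|f\|'_{\tau(t)})$. By Fubini's theorem,
\begin{equation}\label{duh}
\tn{e}\le2\|e(0)\|_{\tau(0)}+2\int_0^T\mathrm e^{-\gamma t}\|\partial_te\|_{\tau(t)}\,dt .
\end{equation}
Consider the ball $\tn{\cU-\cU_\ast}\le\frac12c_1\mathrm e^{-\gamma T}$. Its elements satisfy $\|\cU-\cU_\ast\|_{\tau(t)}\le c_1/2$. Since $\rho/\mu=T/c$, they also satisfy $\int_0^T\rho\|\cU\|'_{\tau(t)}dt\le C$. For two of them, (\ref{lip}) gives
\begin{equation}\label{contr}
2\int_0^T\mathrm e^{-\gamma t}\|\cN(\cU_1)-\cN(\cU_2)\|_{\tau(t)}\,dt\le\Bigl(\frac14+C|\kappa|\Bigr)\tn{\cU_1-\cU_2}.
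\end{equation}
The Picard map $\cU\mapsto\cU(0)+\int_0^t\cN(\cU)$, with the initial value of (\ref{S}), moves $\cU_\ast$ by at most $C|\kappa|$. For small $\kappa_0$ it is therefore a contraction of the ball, with ratio $1/2$. Its fixed point satisfies $\tn{\cU-\cU_\ast}\le C|\kappa|$. The iterates starting from $\cU_\ast$ are holomorphic in $\kappa$, and real for real $\kappa$.
\end{proof}

\subsection{Proof of Proposition \ref{inter}.}

Take $v$ and $g$ from (\ref{vg}), and the analytic data $(\tilde B,\tilde\psi)$. Then (H) holds for every $r$, with $M=M_r$ independent of $\eps$. Fix one value of $r$ and take $K\ge1/\kappa_0$. Proposition \ref{CK} gives a solution $\cU$, and Section 4.2 turns it into $(\tilde U,\tilde\varphi)$.

Suppose for a moment that $\cU$ is bounded in $C([0,T];H^m)$ for every $m$. Then the time derivatives of $X$, $F$, $b$ are bounded too. This follows from (\ref{XF}), (\ref{beq}), Lemma \ref{comm} and the formula $\partial_tT_G=-T_G(\partial_tG)T_G$. Thus $\tilde\varphi$ and
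\[
\delta^{-1}(\tilde U-u_0)=(Fb)\circ X^{-1}+\delta^{-1}(v-u_0)
\]
are bounded families. By (\ref{gauge}) and Lemma \ref{comm}, $\PP_{\tilde\psi}\tilde B-\PP_\psi B=\Oi$. So $(\tilde U,\tilde\varphi)$ is then a WKB family with data $(B,\psi)$.

\pt{Assertion i).} Let $r'>r$. If $\kappa\to0$, Proposition \ref{CK} applies with the index $r'$ for $\eps\le\eps_{r'}$. The Picard iterates do not depend on the index, so the solution is the same. Hence $\cU$ is bounded in $H^{r'}$ for $\eps\le\eps_{r'}$. For the other values of $\eps$, use (\ref{N4}).

\pt{Assertion ii): an approximate solution of (\ref{S}).} Let $(U,\varphi)$ be a WKB family with data $(B,\psi)$, and let $X$ now be the flow of $\bar U$. By the eikonal equation, $\varphi-\tilde\psi\circ X^{-1}=\Oi$. After the substitution (\ref{gauge}) we may assume that $\varphi=\tilde\psi\circ X^{-1}$.

Define $b$ by (\ref{defb}), and let $\cV=(\rho^{-1}(X-X_0),\nabla X-F_0,b)$. Since $\bar U-v=O(\delta)$ in every $H^m$, the same is true of $X-X_0$. So $\cV$ is a bounded family. Also $\cV(0)-\cU(0)=\Oi$, and the first two equations of (\ref{S}) hold exactly.

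We have $\Div\bar b=0$ and $D_{\tilde\psi}\cdot b=\Oi$. By Lemma \ref{star}, $(1-\PP^\eps)\partial_tb=\Oi$. Apply $T_GF^T$ to (\ref{ident}), and note that $T_G$ vanishes on $\cH^\perp$ and $T_GG\,\PP^\eps=\PP^\eps$. We obtain (\ref{beq}) up to $\Oi$. In short,
\[
\partial_t\cV=\cN(\cV)+\Oi .
\]

\pt{Assertion ii): comparison.} Let $e=\cU-\cV$. As long as $\|e\|_{H^r}\le c_1/2$, both functions lie in $\cO_0$. Moreover $\rho\|\cU\|'_0\le C$, and $\rho\|\cV\|_0'\le1$ for small $\eps$. So (\ref{lip}) with $\tau=0$ gives
\[
\|\partial_te\|_{H^r}\le C\|e\|_{H^r}+C\delta\|e\|_{H^{r+1}}+\Oi .
\]
Split $e$ at the frequency $N/\delta$, where $N\ge1$. By (\ref{N4}), the part of $\cU$ at frequencies above $\lambda$ has $H^{r+1}$ norm at most $C\rho^{-1}\mathrm e^{-c\rho\lambda}$. The part of $\cV$ above $1/\delta$ is $\Oi$. Hence
\[
\delta\|e\|_{H^{r+1}}\le CN\|e\|_{H^r}+C\mathrm e^{-cN/\kappa}+\Oi,
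\]
and Gronwall's lemma yields
\[
\|e(t)\|_{H^r}\le C\,\mathrm e^{CNT}\bigl(\mathrm e^{-cN/\kappa}+\Oi\bigr).
\]
Here $c$ and $C$ do not depend on $\cV$ or $N$. Take $K$ so large that $cK\ge CT+1$, and take $N=j\,|\ln\eps|$. We find $\|e\|_{H^r}=O(\eps^j)$ for every $j$. In particular, for small $\eps$ the condition $\|e\|_{H^r}\le c_1/2$ persists on $[0,T]$.

By (\ref{N4}), each $H^m$ norm of $e$ is bounded by a power of $\eps^{-1}$. Interpolation shows that these norms are all $O(\eps^j)$ for every $j$. So $\cU$ is bounded in every $H^m$, and $(\tilde U,\tilde\varphi)$ is a WKB family, as explained above. Composing with the inverse flows, and interpolating in time, gives ii). \qed

\subsection{Proof of Theorem \ref{large}.}

\pt{Existence.} Take $v=g=0$ on the time interval $[0,1]$. The data satisfy (H) with a fixed $\rho$. Apply Proposition \ref{CK} with the fixed value $\delta=\kappa_0\rho$, for all $\eps\in[0,1]$, where $B^0=B_0$. For $\eps>0$, Section 4.2 gives a solution $u$ of $(\cE)$ with initial value $\delta\,\PP[B^\eps]_\psi$. Then $\delta^{-1}u(t/\delta,x)$ is the required solution, on $[0,\delta]$. The bounds follow from (\ref{N4}).

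\pt{Expansion.} By (\ref{exp}), (\ref{N3}) and Lemma \ref{anaT}, $\PP^\eps$ has an expansion to every order in $\eps$, as an operator from $E_\tau$ to $E_{\tau'}$ with $\tau'<\tau$. Here $G_0=I$. Indicating the dependence on $\eps$, (\ref{neum}) gives
\[
T_G^\eps-T_G^0=(1+\PP^\eps\Gamma)^{-1}(\PP^\eps-\PP^0)(1-\Gamma T_G^0).
\]
By iteration, $\cN^\eps$ also has an expansion to every order. Its coefficients and normalized remainders are bounded holomorphic maps from $\cO_\tau$ to $E_{\tau'}$.

The estimates (\ref{duh}) and (\ref{contr}) remain true when $\tau(t)$ is replaced by $\tau(t)-\sigma$, for $0<\sigma<\tau_0/2$. By differentiation, (\ref{contr}) also holds for the linear operator $d\cN^0(\cU^0)$. We claim that, for all $N\ge1$,
\[
\cU^\eps=\sum_{k<N}\eps^k\cU_k+\eps^N\cR^\eps_N,\qquad\cU_0=\cU^0,
\]
where $\cU_k$ and $\cR_N^\eps$ are bounded in $E_{\tau(t)-\sigma}$ for every such $\sigma$.

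For $N=1$, apply (\ref{duh}) and (\ref{contr}) to $\cU^\eps-\cU^0$. If the claim holds for $N$, Taylor's formula gives
\[
\partial_t\cR_N^\eps=d\cN^0(\cU^0)\,\cR_N^\eps+\cG_N+O(\eps),\qquad\cR^\eps_N(0)=\cG_N^0+O(\eps),
\]
in the same spaces, where $\cG_N$ and $\cG_N^0$ do not depend on $\eps$. Let $\cU_N$ solve this linear problem without the terms $O(\eps)$. It exists by the same contraction argument, and (\ref{duh}), (\ref{contr}) give $\cR_N^\eps-\cU_N=O(\eps)$. This proves the claim.

Composition with $X^{-1}$ gives the expansions of $U^\eps$ and $\varphi^\eps$. In the exact equations (\ref{wkb}), replace $\eps^{-1}U^*\cdot\nabla\varphi$ by $-\partial_\theta^{-1}\Div U^*$. Letting $\eps\to0$ and using (\ref{exp}), we obtain (\ref{modul}).

\pt{Analyticity in time.} Since $\cA=0$, the Picard iterates depend on $(t,\kappa)$ only through $\kappa t$. So $\cU^0$ is holomorphic in time near $t=0$. By (\ref{N4}), $X$ is also holomorphic in $y$ on a fixed strip, where $X-y=O(|t|)$. For small complex $t$, the inverse $X^{-1}$ is then holomorphic on a narrower strip. The same holds for $\varphi^{(0)}=\psi\circ X^{-1}$, and $\varphi^{(0)}-\psi$ is bounded there. It remains to reduce $T$. \qed

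\section{Stability of the oscillations.}

We now prescribe the initial value exactly:
\begin{equation}\label{cauchy}
u^\eps(0)=u_0(0)+\eps^a\,\PP[B]_\psi .
\end{equation}
The projector has no effect when $[B]_\psi$ is divergence free. Two questions arise, as in \cite[Section 5]{C}. The first is whether the life span of $u^\eps$ stays bounded below; it is left open there for $d\ge3$. The second is whether $u^\eps$ follows the WKB expansion.

\subsection{Stability up to the index $1/(1-a)$.}

\begin{theo}\label{stab}
Let $0<a<1$ and $1\le s\le1/(1-a)$. Assume that $u_0(0)\in G^s$, that $B$ is bounded in $G^s$, and that $\nabla\psi$ is bounded in $G^s_b$. Let $(U,\varphi)$ be a WKB family with data $(B,\psi)$. For every $m$ there is $T_m\in(0,T]$ such that, for small $\eps$, the solution of $(\cE)$ and (\ref{cauchy}) is smooth on $[0,T_m]$ and
\[
\sup_{t\le T_m}\|u^\eps-[U]_\varphi\|_{H^m}=O(\eps^N)\qquad\text{for all }N .
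\]
If $s<1/(1-a)$, one can take $T_m=T$.
\end{theo}

For $a=1/l$ the condition reads $s\le l/(l-1)$. It allows compactly supported profiles for every $l$.

\begin{proof}
Increasing $s$ if necessary, assume $s>1$. The Gevrey bounds and Bernstein's inequalities give $\sigma>0$ such that, for all $m$ and all $\lambda\ge1$,
\begin{equation}\label{tail}
\|(1-S_\lambda)B\|_{H^m}+\|(1-S_\lambda)u_0(0)\|_{H^m}+\|(1-S_\lambda)\psi\|_{W^{m,\infty}}\le C_m\,\mathrm e^{-\sigma\lambda^{1/s}}.
\end{equation}
Put $\rho=K\delta$ and $\Lambda=(c_0/\rho)^{s/(s-1)}$, and define
\[
\tilde\psi=S_\Lambda\psi,\qquad\tilde B=S_\Lambda B+\delta^{-1}(S_\Lambda-S_{\Lambda_0})u_0(0).
\]
For small $\eps$ we have $\Lambda\ge\Lambda_0$ and $\rho\le\delta^{1/2}$.

Decompose these functions into dyadic blocks of frequency $\lambda\le\Lambda$. Passing to the strip of width $\rho$ multiplies the norm of a block by at most $\mathrm e^{C\rho\lambda}\le\mathrm e^{Cc_0\lambda^{1/s}}$. If $c_0$ is small, this is absorbed by (\ref{tail}). The blocks in the second term of $\tilde B$ have $\lambda\ge c\,\delta^{-1/2}$, so this term is $\Oi$ on the strip. Thus the bounds required in Proposition \ref{inter} hold for small $\eps$, with constants independent of $K$. Fix $K$ as in that proposition.

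We obtain a solution $\tilde u=[\tilde U]_{\tilde\varphi}$ of $(\cE)$ on $[0,T]$, with $\tilde u-[U]_\varphi=\Oi$. In particular,
\[
\|(\eps\nabla)^\alpha\nabla\tilde u\|_{L^\infty}\le C_\alpha\,\eps^{a-1}.
\]
By (\ref{restr}), $\tilde u(0)=S_\Lambda u_0(0)+\delta\,\PP[S_\Lambda B]_{S_\Lambda\psi}$. So by (\ref{tail}) the difference $z=u^\eps-\tilde u$ satisfies
\[
\|z(0)\|_{H^m}\le C_m\exp\bigl(-c\,\eps^{-a/(s-1)}\bigr).
\]

We may assume $m>d/2+1$. Let $\|z\|_{m,\eps}^2=\sum_{|\alpha|\le m}\|(\eps\nabla)^\alpha z\|_{L^2}^2$. The usual energy estimate for the equation $\partial_tz+((\tilde u+z)\cdot\nabla)z+(z\cdot\nabla)\tilde u+\nabla q=0$ is
\[
\frac d{dt}\|z\|_{m,\eps}\le C_m\bigl(\eps^{a-1}+\|\nabla z\|_{L^\infty}\bigr)\|z\|_{m,\eps}.
\]
Also $\|\nabla z\|_{L^\infty}\le C\eps^{-m}\|z\|_{m,\eps}$. As long as $\|\nabla z\|_{L^\infty}\le1$, we therefore have
\[
\|z(t)\|_{m,\eps}\le C_m\exp\bigl(2C_m\,t\,\eps^{-(1-a)}-c\,\eps^{-a/(s-1)}\bigr).
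\]
The condition $s\le1/(1-a)$ is equivalent to $a/(s-1)\ge1-a$. So the right-hand side is exponentially small for $t\le T_m=\min(T,c/4C_m)$. If the inequality is strict, it is exponentially small on all of $[0,T]$. The bound on $\nabla z$ thus persists, and the solution continues smoothly.
\end{proof}

\subsection{Instability beyond that index.}

Let $\Omega=\TT^d$, $u_0=0$ and $\psi=x_2$. For any periodic function $V$, the shear flow $\eps^aV(x_2/\eps)e_1$ is a stationary solution. It comes from an exact WKB family.

\begin{theo}\label{inst}
Let $0\le a<1$ and $s>1/(1-a)$. Let $V$ be any nonconstant real analytic function on $\TT$. There are $c>0$, a sequence $\eps\to0$, times $t_\eps\to0$, and profiles $B^\eps$ with $\|B^\eps-V(\theta)e_1\|_{G^s}=O(\eps^N)$ for all $N$, such that the solution of $(\cE)$ and (\ref{cauchy}) satisfies
\[
\|u^\eps(t_\eps)-\eps^aV(x_2/\eps)e_1\|_{L^2}\ge c\,\eps^a .
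\]
\end{theo}

The error is as large as the wave. Hence the index in Theorem \ref{stab} is optimal, and for $a=0$ analyticity in Theorem \ref{large} cannot be replaced by any Gevrey class with $s>1$.

The two ingredients are classical. They are the long wave instability of periodic shear flows (see \cite{BFY}), and the passage from linear to nonlinear instability \cite{Gr2,BGS}. We include the arguments because we need an analytic perturbation.

\begin{proof}
The solutions will depend only on $(x_1,x_2)$, so we take $d=2$.

\emph{An unstable mode.} A mode with stream function $\mathrm e^{ik(x_1-ct)}(V-c)\chi(x_2)$ solves the equations linearized at $V(x_2)e_1$ if and only if
\begin{equation}\label{ray}
\bigl((V-c)^2\chi'\bigr)'=k^2(V-c)^2\chi .
\end{equation}
For $\mathrm{Im}\,c>0$, the monodromy matrix of this equation has determinant $1$. Its trace is holomorphic in $c$ and equals
\[
2+k^2I(c)+O(k^4),\qquad I(c)=\int_\TT(V-c)^2\ \int_\TT(V-c)^{-2},
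\]
locally uniformly in $c$. The function $I$ tends to $1$ as $c\to i\infty$. It vanishes at $c=\bar V+i\|V^*\|_{L^2}$. By Hurwitz's theorem, for all small $k\ne0$ the trace equals $2$ at some $c$ with $\mathrm{Im}\,c>0$, and (\ref{ray}) then has a periodic solution. Fix $k=2\pi/\ell$, where $\ell$ is a large integer, and work on $(\RR/\ell\ZZ)\times\TT$.

Write the velocity as $Ve_1+w$, with $w=\nabla^\perp\Delta^{-1}\omega$ and $\omega$ of mean zero. Then
\[
\partial_t\omega=\cL\omega-w\cdot\nabla\omega,\qquad\cL\omega=-V\partial_1\omega+V''w_2 .
\]
On $L^2$, the operator $\cL$ is a compact perturbation of the generator of a unitary group. Its essential growth bound is therefore zero. Its growth bound $\gamma$ is positive by what precedes, so $\gamma$ is the real part of an eigenvalue $\lambda$ \cite[Section IV.2]{EN}. Also $\|\mathrm e^{t\cL}\|\le C\mathrm e^{3\gamma t/2}$.

The eigenfunction can be taken in the form $\omega_1=\mathrm e^{ik_1x_1}\hat\omega(x_2)$, with $k_1\neq0$. It is analytic, by (\ref{ray}) with a nonreal $c$. We normalize it so that $\|\mathrm{Re}(\mathrm e^{\lambda t}\omega_1)\|_{L^2}=\mathrm e^{\gamma t}$.

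\emph{Nonlinear growth.} Solve the equation with $\omega(0)=\eta\,\mathrm{Re}\,\omega_1$, and put $A(t)=\eta\,\mathrm e^{\gamma t}$. For a small $h>0$, let
\[
Y^2=\sum_{i+j\le3}h^{2j}\,\|\partial_1^i\partial_2^j\omega\|_{L^2}^2 .
\]
Each commutator with $V\partial_1$ removes at least one $\partial_2$, and so contributes $O(h)Y$. The term $V''w_2$ contributes $C\|\omega\|_{H^2}\le hY+C_h\|\omega\|_{L^2}$. Fixing $h$ small, we get
\[
Y'\le(\gamma/4+CY)\,Y+C\|\omega\|_{L^2}.
\]
As long as $CY\le\gamma/4$ and $\|\omega\|_{L^2}\le2A$, this gives $Y\le C_1A$. Duhamel's formula then gives
\[
\|\omega-\eta\,\mathrm{Re}(\mathrm e^{\lambda t}\omega_1)\|_{L^2}\le C\int_0^t\mathrm e^{3\gamma(t-t')/2}A(t')^2\,dt'\le C_2A^2 .
\]
Both conditions therefore persist until $A$ reaches a small constant $A_0$, independent of $\eta$. This happens at the time $t^\eta=\gamma^{-1}\ln(A_0/\eta)$. At that time $\|w\|_{L^2}\ge cA_0-CA_0^2$, which is positive if $A_0$ is small.

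\emph{Scaling.} Let $\eps=1/(\ell j)$ with $j\to\infty$. Choose $\beta$ with $1/s<\beta<1-a$, and let $\eta=\exp(-\eps^{-\beta})$. The field
\[
u^\eps(t,x)=\eps^a\,(Ve_1+w)\bigl(\eps^{a-1}t,x/\eps\bigr)
\]
solves $(\cE)$ on $\TT^2$. Its initial value is (\ref{cauchy}) with
\[
B^\eps=V(\theta)e_1+\eta\,\mathrm{Re}\bigl(\mathrm e^{ik_1x_1/\eps}\,\hat w(\theta)\bigr),
\]
where $\hat w$ is analytic. The last term has $G^s$ norm at most $C\eta\exp(C\eps^{-1/s})$, which is $O(\eps^N)$ for all $N$. The lower bound holds at the time $t_\eps=\eps^{1-a}t^\eta=O(\eps^{1-a-\beta})$, which tends to zero.
\end{proof}

\rem{5.2.1} Theorems \ref{main}, \ref{large} and \ref{stab} hold on $\RR^d$ and on $\TT^d$. The optimality of the index is proved only on the torus, near shear flows. We also do not decide whether the life span of (\ref{cauchy}) is bounded below for arbitrary $C^\infty$ data when $d\ge3$. Theorem \ref{main} shows that it is, after a modification of the data by $\Oi$.

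\end{document}
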